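\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ppad}{\textup{\textsf{PPAD}}}
\newcommand{\pc}{\textup{\textsc{Pure-Circuit}}}
\newcommand{\NAND}{\textup{\textsf{NAND}}}
\newcommand{\PURE}{\textup{\textsf{PURIFY}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\conv}{conv}

\title{Online Learning Is Optimal for Graphical Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every constant $T$, we determine how well an equilibrium of a graphical game
can be approximated in polynomial time by a mixture of $T$ product distributions.
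The answer is the minimax regret of $T$ rounds of adversarial online learning.
Above this value, the players reach such an equilibrium by learning independently.
Below it, the problem is \ppad-complete, even for bounded in-degree. The threshold
is exact for every number of actions, every finite set of allowed payoff vectors,
and every class of deviations, so it covers both correlated and coarse correlated
equilibria. Every lower bound on online regret for such a problem therefore becomes
a computational lower bound, with no loss. For example, an efficiently computable
$\eps$-correlated equilibrium can require $\exp(\eps^{-\Omega(1)})$ product
distributions. Our reduction starts from the recent PCP theorem for \ppad.
\end{abstract}

\section{Introduction}

In a graphical game~\cite{KLS01} the players sit at the vertices of a directed
graph, and each payoff depends only on the actions of a player and her
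in-neighbours. With bounded in-degree, the description of the game has a constant
number of payoffs per player. This makes graphical games a standard setting in
which to ask which equilibria a large population can be expected to reach.

One answer comes from learning. Suppose that the game is played for $T$ rounds, and
that every player runs a no-regret algorithm. The average of the $T$ strategy
profiles is then an approximate coarse correlated equilibrium (CCE). If the players
minimize swap regret, it is an approximate correlated equilibrium
(CE)~\cite{CBL06}. These equilibria are \emph{$T$-sparse}: they are mixtures of $T$
product distributions. A $1$-sparse equilibrium is a Nash equilibrium, so $T$
measures how much correlation we allow in exchange for tractability.

\paragraph{The complexity of finding sparse equilibria.}
A no-regret algorithm treats the other players as an adversary. This looks
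wasteful, because the game is fixed and the other players are predictable. Indeed,
there are dynamics whose total regret is polylogarithmic in $T$~\cite{DFG21}, or
independent of $T$~\cite{LFO26}, at the price of a polynomial dependence on the
number of players. A centralized algorithm has even more freedom. It can read the
whole game, coordinate the players, and revise early rounds after seeing later
ones. How much does this freedom buy?

For $T=1$ and two actions it buys nothing. After hardness had been established for
small errors~\cite{DGP09,Rub18,DFHM24}, Deligkas, Fearnley, Hollender, and
Melissourgos~\cite{DFHM23} proved that finding an $\eps$-Nash equilibrium of a
two-action graphical game is \ppad-complete for every constant $\eps<1/2$. Uniform
play achieves $1/2$, and uniform play is also the optimal online algorithm for a
single round.

For $T\ge2$, lower bounds are known for Markov games~\cite{FGK23}, extensive-form
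games~\cite{AKSZ24,PR24a}, and normal-form games~\cite{CDFGP26}. These reductions
repeat a hard game until the history reveals which component of the mixture is
being played. They need large strategy spaces, and they do not locate a threshold.

\paragraph{Our Contribution.}
We show that the freedom buys nothing for any constant $T$. Fix a number $m$ of
actions, a finite set $U$ of payoff vectors, and a set $\Phi$ of deviations. Let
$\theta_T$ be the least average $\Phi$-regret that an online learner can guarantee
over $T$ rounds, when an adversary picks payoff vectors from the convex hull of $U$.
For graphical games with payoff vectors in this hull, Theorem~\ref{thm:main} gives
the following dichotomy for $\eps$-equilibria that are uniform mixtures of $T$
product distributions.
\begin{itemize}
\item If $\eps>\theta_T$, one can be found in polynomial time.
\item If $0<\eps<\theta_T$, finding one is \ppad-complete, even for bounded
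in-degree.
\end{itemize}
The same holds for non-uniform mixtures, provided that the online learner may also
choose the weights of the rounds.

The choice $U=\{0,1\}^m$ gives all graphical games with $m$ actions. Known results
on online learning now translate directly.
\begin{itemize}
\item For CCE with two actions, the threshold is exactly
$2^{-T}\binom{T-1}{\lfloor (T-1)/2\rfloor}$. This sequence begins
$\frac12,\frac14,\frac14,\frac3{16},\frac3{16},\frac5{32}$, and its first term is
the threshold of~\cite{DFHM23}.
\item For CE with sufficiently many actions, accuracy $\eps$ requires sparsity
$\exp(\eps^{-\Omega(1)})$. Anagnostides et al.~\cite{AKSZ24} asked whether the
swap regret guarantees of~\cite{DDFG24,PR24b} are tight when learning in games.
For efficient algorithms in graphical games, the best guarantee is exactly the
adversarial one.
\end{itemize}
The in-degree in the general theorem is a very large constant. For two actions we
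also show that in-degree $T^{O(1)}$ is enough to force total regret $\sqrt T/4$
(Theorem~\ref{thm:degree}).

All of our hardness proofs are reductions from the version of \pc\ in which a small
constant fraction of the gates may fail. Its \ppad-hardness is the PCP-for-\ppad\
conjecture~\cite{BPR16,DFHM26}, which was proved in a recent preprint~\cite{Ope26}.
We use that result as a black box.

Two things stand between an online lower bound and a computational one. First, a
game has no memory. Its payoffs depend only on the current profile, and the $T$
profiles need not be produced in any order. We construct a \emph{memoryless}
adversary against which any $T$ profiles can be sorted so that they look like the
moves of an online learner. Second, this adversary is discontinuous, while expected
payoffs in a game are continuous. We therefore run many copies of it, and round
their inputs jointly. Any rounding has boundaries, but we arrange that it is
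\ppad-hard to put even a small fraction of the copies near one.

\paragraph{Further Related Work.}
Sparse equilibria were used as a route to lower bounds for learning by Foster,
Golowich, and Kakade~\cite{FGK23}. For normal-form games, Anagnostides, Kalavasis,
and Sandholm~\cite{AKS24} gave sum-of-squares lower bounds. Chen et
al.~\cite{CDFGP26} proved \ppad-completeness for three-player CCE at constant
sparsity and inverse-polynomial accuracy, and gave an algorithm with sparsity
$O(1/\eps)$ for two players. Tsuchiya~\cite{Tsu26} proved regret lower bounds for
learning dynamics in matrix games. For $T=1$, Deng et al.~\cite{DLWZ26} amplified
hardness with a constant number of players, assuming the exponential time
hypothesis for \ppad.

Several of our tools are borrowed. Measuring a mixed strategy through many copies of
a player is the method of~\cite{DFHM23}. Decoding a function into a short list of
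coordinates follows the analysis of long codes~\cite{Has01}. Digraphs of large
girth in which all small sets are dominated are due to Anbalagan et
al.~\cite{AHLNVW15}. Our rounding combines expander walks~\cite{AKS87} with a
betting argument in the spirit of defensive forecasting~\cite{VTS05}.

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$, and $\Delta_k$ for the set of probability
distributions on $[k]$. We let $\clip(x)=\max(-1,\min(1,x))$. Lipschitz constants
refer to the $\ell_\infty$ norm.

\subsection{Graphical Games}

A graphical game has one player for each vertex of a directed graph, and each player
has action set $[m]$, where $m\ge2$. For each action profile of the in-neighbours of
player $i$, the input lists a rational \emph{payoff vector} in $[0,1]^m$, whose
$a$th entry is her payoff for action $a$. A \emph{strategy profile} $s$ gives each
player a mixed strategy $s_i\in\Delta_m$. We write $u_i(s)\in[0,1]^m$ for the
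expected payoff vector of $i$ when actions are drawn independently from $s$.

Throughout, $U\subseteq[0,1]^m$ is a fixed non-empty finite set of rational vectors.
A \emph{$U$-game} is a graphical game whose payoff vectors all lie in $\conv(U)$.

\paragraph{Sparse equilibria.}
Fix a non-empty set $\Phi$ of maps $\phi:[m]\to[m]$, called \emph{deviations}. The
gain from applying $\phi$ to a strategy $p$, against a payoff vector $u$, is
\[
g_\phi(p,u)=\sum_{a\in[m]}p(a)\,\bigl(u(\phi(a))-u(a)\bigr).
\]
This function is bilinear. For $p,p'\in\Delta_m$ and $u,u'\in[0,1]^m$ we have
$|g_\phi(p,u)|\le1$ and
\begin{equation}\label{eq:lip}
|g_\phi(p,u)-g_\phi(p',u')|\le\|p-p'\|_1+2\|u-u'\|_\infty.
\end{equation}
A \emph{$T$-sparse $\eps$-equilibrium} consists of strategy profiles
$s^1,\dots,s^T$ and weights $w\in\Delta_T$ with
\[
\sum_{t=1}^T w_t\,g_\phi\bigl(s_i^t,u_i(s^t)\bigr)\le\eps
\qquad\text{for every player $i$ and every $\phi\in\Phi$.}
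\]
It is \emph{uniform} if $w_t=1/T$ for all $t$. It is an $\eps$-CCE when $\Phi$
consists of the constant maps, and an $\eps$-CE when $\Phi$ consists of all maps.
In computational problems, $m$, $U$, $\Phi$, $T$ and $\eps>0$ are constants, and
solutions are rational. Repeating an $\eps$-Nash equilibrium $T$ times gives a
solution, so these problems lie in \ppad~\cite{DGP09}.

\subsection{Online Learning}

A \emph{learner} chooses, for $t=1,\dots,T$, a strategy $p^t\in\Delta_m$ as a
function of the earlier payoff vectors $u^1,\dots,u^{t-1}$. Its \emph{regret} for
weights $w\in\Delta_T$ is
\[
\sup_{u^1,\dots,u^T\in\conv(U)}\ \max_{\phi\in\Phi}\ \sum_{t=1}^T w_t\,g_\phi(p^t,u^t).
\]
Let $V(w)$ be the infimum of this quantity over all learners. Our two thresholds are
\[
\theta_T=V(1/T,\dots,1/T)
\qquad\text{and}\qquad
\theta_T^*=\inf_{w\in\Delta_T}V(w).
\]

Both the upper and the lower bound turn a finite table into a learner. Given
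$b\in\Delta_r$, a \emph{plan} is a list of functions $p_i:U^{i-1}\to\Delta_m$ for
$i\in[r]$. Its \emph{cost} is
\[
\max_{\alpha\in U^r}\ \max_{\phi\in\Phi}\ \sum_{i=1}^r b_i\,
g_\phi\bigl(p_i(\alpha_1,\dots,\alpha_{i-1}),\alpha_i\bigr).
\]

\begin{lemma}\label{lem:plan}
Let $w\in\Delta_T$, and split the rounds into consecutive batches of total weights
$b_1,\dots,b_r$. For every plan for $b$, there is a learner whose regret for $w$ is
at most the cost of the plan. If $w$ and the plan are fixed and rational, then the
learner runs in polynomial time.
\end{lemma}
\begin{proof}
After batch $i$, the learner computes the weighted average $\bar u_i\in\conv(U)$ of
the payoff vectors in that batch. If $b_i=0$, it takes any $\bar u_i\in U$. It then
finds, by linear programming, a distribution $\lambda_i$ on $U$ with mean
$\bar u_i$. Throughout batch $i$ it plays $\E\,p_i(\alpha_1,\dots,\alpha_{i-1})$,
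where the $\alpha_j\sim\lambda_j$ are independent.

Fix the payoff sequence and $\phi$. By bilinearity and independence, the total
weighted gain is
\[
\sum_i b_i\,g_\phi\bigl(\E\,p_i(\alpha_1,\dots,\alpha_{i-1}),\bar u_i\bigr)
=\E\sum_i b_i\,g_\phi\bigl(p_i(\alpha_1,\dots,\alpha_{i-1}),\alpha_i\bigr),
\]
which is at most the cost.
\end{proof}

\subsection{The \pc\ Problem}

We use \pc~\cite{DFHM24} in the form given in~\cite{DFHM26}. An instance has nodes
$[n]$ and a set of gates, and each node is an output of exactly one gate. An
assignment gives each node a value in $\{0,1,\bot\}$. There are two types of gate.
\begin{itemize}
\item A \NAND\ gate has two inputs and one output. If both inputs are $1$, the
output must be $0$. If some input is $0$, the output must be $1$.
\item A \PURE\ gate has one input and two outputs. At least one output must lie in
$\{0,1\}$. If the input lies in $\{0,1\}$, both outputs must equal it.
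\end{itemize}
The next theorem is proved in~\cite{Ope26} for generalized circuits. That version
is equivalent to the one below by~\cite[Theorem~2.2]{DFHM26}.

\begin{theorem}[\cite{Ope26,DFHM26}]\label{thm:pcp}
There is a constant $\delta\in(0,1/2)$ such that it is \ppad-hard to find an
assignment that violates at most a $2\delta$ fraction of the gates of a \pc\
instance.
\end{theorem}

We fix this $\delta$, and call such an assignment a \emph{solution}. There are at
least $n/2$ gates, so any assignment that violates at most $\delta n$ gates is a
solution.

\section{Stable Rounding}\label{sec:round}

Fix a \pc\ instance with $n$ nodes. In this section we use it to round many numbers
at once, in such a way that making many of the rounded values unstable requires
solving the instance.

\paragraph{The gates.}
A vector $z\in\R^n$ encodes an assignment: node $v$ gets $1$ if $z_v\ge1/2$, gets
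$0$ if $z_v\le-1/2$, and gets $\bot$ otherwise. We give each node a target value.
\begin{itemize}
\item For a \NAND\ gate with inputs $v',v''$ and output $v$, let
$f_v(z)=\clip(-2\min(z_{v'},z_{v''}))$.
\item For a \PURE\ gate with input $v$ and outputs $v',v''$, let
$f_{v'}(z)=\clip(4z_v+1)$ and $f_{v''}(z)=\clip(4z_v-1)$.
\end{itemize}
Define $G:\R^n\to[-1,1]^n$ by $G_v(z)=\clip\bigl(2(z_v-f_v(z))\bigr)$. Each $G_v$
is $10$-Lipschitz and reads at most three coordinates, one of which is $z_v$.

\begin{lemma}\label{lem:G}
Let $z\in\R^n$. Then $z_vG_v(z)\ge-1$ for every $v$. Moreover, if at most
$\delta n$ nodes have $|G_v(z)|=1$, then $z$ encodes a solution.
\end{lemma}
\begin{proof}
The first claim is clear when $|z_v|\le1$. When $|z_v|>1$, the numbers $z_v$ and
$G_v(z)$ have the same sign.

If $|G_v(z)|<1$, then $|z_v-f_v(z)|<1/2$. Such a node gets value $1$ if
$f_v(z)=1$, and value $0$ if $f_v(z)=-1$. Consider a gate whose outputs are all of
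this kind. For a \NAND\ gate, the target is $-1$ if both inputs get $1$, and it is
$1$ if some input gets $0$. For a \PURE\ gate, both targets are $1$ if the input
gets $1$, and both are $-1$ if it gets $0$. In addition, $z_v\ge0$ gives
$f_{v'}(z)=1$, and $z_v\le0$ gives $f_{v''}(z)=-1$. So the gate is satisfied. Hence
at most $\delta n$ gates are violated.
\end{proof}

\paragraph{Signs.}
We next build a continuous substitute for the coordinatewise sign function. By
continuity it must take values strictly between $-1$ and $1$, but it is hard to make
this happen in many coordinates at once.

\begin{lemma}\label{lem:sign}
For every constant $\eta\in(0,1)$ there is a constant $L=(2/\eta)^{O(1)}$, with
$L\ge1$, for which the following holds. In polynomial time we can construct a
non-empty set $J$, which depends only on $n$ and $\eta$, and a polynomial-time
computable map $\sigma:\R^J\to[-1,1]^J$ such that:
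\begin{enumerate}
\item if $\xi_j\ge1$ then $\sigma_j(\xi)=1$, and if $\xi_j\le-1$ then
$\sigma_j(\xi)=-1$;
\item each $\sigma_j$ is $L$-Lipschitz and depends on a known set of at most $L$
coordinates;
\item from any rational $\xi$ with $|\sigma_j(\xi)|<1$ for more than $\eta|J|$
indices $j$, we can compute a solution in polynomial time.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a $d_0$-regular undirected multigraph on $[n]$ whose random walk matrix $M$ has
norm at most $\delta/10$ on the vectors orthogonal to the constants. Such expanders
can be built in polynomial time, with $d_0$ depending only on
$\delta$~\cite[Chapter~21]{AB09}. Let $B=\lceil20/\delta\rceil$, and let
$k=O(\log(2/\eta))$ be the least integer with $2(1-\delta/20)^{k-1}\le\eta^2$.

Let $J$ be the set of the $nd_0^{k-1}$ walks with $k-1$ steps, where parallel edges
are distinguished. We write $j(1),\dots,j(k)$ for the nodes of walk $j$.

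Each walk holds a \emph{position} and a \emph{wealth}, initially
$y_{0,j}=\clip(\xi_j)$ and $W_{0,j}=1$. In stage $i=1,\dots,k$ we compute, for all
nodes $v$ and walks $j$,
\begin{align*}
z_{i,v}&=B\cdot\frac{\sum_{j:\,j(i)=v}W_{i-1,j}\,y_{i-1,j}}{\sum_{j:\,j(i)=v}W_{i-1,j}},
& s_{i,v}&=G_v(z_i),\\
y_{i,j}&=\clip\bigl(B(2y_{i-1,j}+s_{i,j(i)})\bigr),
& W_{i,j}&=W_{i-1,j}\bigl(1-\tfrac12\,y_{i-1,j}\,s_{i,j(i)}\bigr).
\end{align*}
The output is $\sigma_j(\xi)=y_{k,j}$. Wealth is always multiplied by a factor in
$[1/2,3/2]$, so it stays positive. As $k$ is constant, $\sigma$ can be evaluated
exactly in polynomial time.

\emph{Property 1.} If $y_{i-1,j}=1$, then $2y_{i-1,j}+s_{i,j(i)}\ge1$, and so
$y_{i,j}=1$. The same holds for $-1$. Thus a position never changes once it reaches
$\pm1$.

\emph{Property 2.} Suppose that a change of input moves every $y_{i-1,j}$ and every
$\ln W_{i-1,j}$ by at most $e$. Consider a weighted average
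$\mu=\sum_j\pi_jy_j$ with $\pi_j$ proportional to $W_j$. Its partial derivatives in
$y_j$ and in $\ln W_j$ are $\pi_j$ and $\pi_j(y_j-\mu)$, and their absolute values
sum to at most $3$. So $z_i$ moves by at most $3Be$, and $s_i$ by at most $30Be$.
It follows that $y_{i,j}$ moves by at most $B(2e+30Be)$, and $\ln W_{i,j}$ by at
most $2e+30Be$. Both bounds are at most $32B^2e$. Hence $\sigma$ is
$(32B^2)^k$-Lipschitz.

For locality, fix $j$ and put $P_k=\{j(k)\}$. Going backwards, let
$P_i'\supseteq P_i$ be the set of nodes read by the functions $G_v$ with
$v\in P_i$, and let $P_{i-1}$ be the set of expander neighbours of $P_i'$. A walk
whose $i$th node lies in $P_i'$ has its $i'$th node in $P_{i'}$ for all $i'<i$, and
it starts in $P_1'$. By induction on $i$, the values $s_{i,v}$ with $v\in P_i$
depend only on the inputs of walks that start in $P_1'$. The same is then true of
$\sigma_j$. There are at most $3(3d_0)^{k-1}d_0^{k-1}$ such walks, so we can take
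$L=\max(32B^2,3d_0^2)^k$.

\emph{Property 3.} We compute $z_1,\dots,z_k$ and check whether any of them encodes
a solution. Suppose that none does. By Lemma~\ref{lem:G}, each set
$V_i=\{v:|s_{i,v}|=1\}$ then has at least $\delta n$ elements. Call a walk $j$
\emph{undecided} if $|y_{k,j}|<1$. We show that at most $\eta|J|$ walks are
undecided, because undecided walks become rich while the total wealth hardly grows.
Below, $j$ is a uniformly random walk.

By the definition of $z_{i,v}$ and by Lemma~\ref{lem:G},
\[
\sum_{j:\,j(i)=v}W_{i,j}
=\Bigl(1-\frac{z_{i,v}s_{i,v}}{2B}\Bigr)\sum_{j:\,j(i)=v}W_{i-1,j}
\le\Bigl(1+\frac1{2B}\Bigr)\sum_{j:\,j(i)=v}W_{i-1,j}.
\]
Summing over $v$ and iterating gives
\begin{equation}\label{eq:total}
\E\,W_{k,j}\le\Bigl(1+\frac1{2B}\Bigr)^k.
\end{equation}

Now let $j$ be undecided, so that none of its positions is $\pm1$. In stage $i$,
write $y=y_{i-1,j}$ and $s=s_{i,j(i)}$. Then $|2y+s|<1/B$, and therefore
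\[
1-\frac{ys}2=1+\frac{s^2}4-\frac{s(2y+s)}4
\ge\Bigl(1+\frac{s^2}4\Bigr)\Bigl(1-\frac1{4B}\Bigr).
\]
Let $N_j$ be the number of stages $i$ with $j(i)\in V_i$. Every undecided walk
satisfies
\begin{equation}\label{eq:rich}
W_{k,j}\ge\Bigl(\frac54\Bigr)^{N_j}\Bigl(1-\frac1{4B}\Bigr)^k.
\end{equation}

It remains to see that $N_j$ is usually large. Let $F_i$ be the diagonal matrix with
entries $\sqrt{4/5}$ on $V_i$ and $1$ elsewhere. With the inner product normalized
so that $\|\mathbf1\|=1$, we have $\|F_i\mathbf1\|^2\le1-\delta/5$ and
\[
\E\,(4/5)^{N_j}
=\bigl\langle F_1\mathbf1,\ (F_1MF_2)(F_2MF_3)\cdots(F_{k-1}MF_k)\,F_k\mathbf1\bigr\rangle.
\]
The matrix $M$ is the projection onto the constants plus a matrix of norm at most
$\delta/10$. Thus
$\|F_iMF_{i+1}\|\le\|F_i\mathbf1\|\,\|F_{i+1}\mathbf1\|+\delta/10\le1-\delta/10$,
and
\begin{equation}\label{eq:walk}
\E\,(4/5)^{N_j}\le(1-\delta/10)^{k-1}.
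\end{equation}
We apply \eqref{eq:rich}, and then Cauchy--Schwarz with \eqref{eq:total} and
\eqref{eq:walk}. Since $(1+\frac1{2B})/(1-\frac1{4B})\le1+\frac1B\le1+\frac\delta{20}$,
we get
\begin{align*}
\Pr[j\text{ is undecided}]^2
&\le\Bigl(1-\frac1{4B}\Bigr)^{-k}\Bigl(\E\sqrt{W_{k,j}\,(4/5)^{N_j}}\Bigr)^2\\
&\le(1+\delta/20)^k(1-\delta/10)^{k-1}
\le2(1-\delta/20)^{k-1}\le\eta^2.\qedhere
\end{align*}
\end{proof}

\paragraph{Rounding.}
From now on we call the elements of $J$ \emph{blocks}. Each block holds a vector
$X_j\in[0,1]^D$, and we write $X=(X_j)_{j\in J}$.

\begin{lemma}\label{lem:round}
For all constants $D,q\in\mathbb N$ and $\eta\in(0,1)$ there are constants $L\ge1$
and $\gamma\in(0,1)$, with $L$ and $1/\gamma$ at most $(2Dq/\eta)^{O(1)}$, for which
the following holds. In polynomial time we can construct a non-empty set $J$ and
polynomial-time computable maps
$\rho_j:([0,1]^D)^J\to\{0,\frac1q,\dots,1\}^D$, for $j\in J$, such that:
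\begin{enumerate}
\item $\|\rho_j(X)-X_j\|_\infty\le1/q$ for all $X$;
\item each $\rho_j$ depends on a known set of at most $L$ blocks;
\item from any rational $X$ at which more than $\eta|J|$ blocks are unstable, we can
compute a solution in polynomial time.
\end{enumerate}
Here block $j$ is \emph{stable} at $X$ if $\rho_j(X')=\rho_j(X)$ whenever
$\|X'-X\|_\infty\le\gamma$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sign} with parameter $\eta/(Dq)$, and let $\gamma=1/(4qL)$. For
$e\in[D]$ and $h\in[q]$, define $\xi^{e,h}\in\R^J$ by
$\xi^{e,h}_j=2(qX_{j,e}-h)+1$. Set
\[
\rho_j(X)_e=\frac1q\,\bigl|\{h\in[q]:\sigma_j(\xi^{e,h})>0\}\bigr|.
\]
Every $h\le qX_{j,e}$ is counted, and no $h\ge qX_{j,e}+1$ is counted. This gives the
first property. The second is inherited from $\sigma$.

Moving $X$ by at most $\gamma$ moves each $\sigma_j(\xi^{e,h})$ by at most
$2q\gamma L=1/2$. So an unstable block has $|\sigma_j(\xi^{e,h})|<1$ for some pair
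$(e,h)$. If more than $\eta|J|$ blocks are unstable, then one pair accounts for more
than $\eta|J|/(Dq)$ of them, and Lemma~\ref{lem:sign} yields a solution.
\end{proof}

\section{Sparse Equilibria}\label{sec:sparse}

We treat uniform and general weights together. Let $\cW$ be either
$\{(1/T,\dots,1/T)\}$ or $\Delta_T$, and let $\theta=\inf_{w\in\cW}V(w)$. Thus
$\theta$ is $\theta_T$ or $\theta_T^*$. In this section, all equilibria are required
to have weights in $\cW$. Note that $\cW$ is closed under permuting the rounds.

\paragraph{An easy upper bound.}
The algorithm lets every player learn on her own.

\begin{theorem}\label{thm:upper}
For every constant $\eps>\theta$, a $T$-sparse $\eps$-equilibrium of a $U$-game can
be found in polynomial time.
\end{theorem}
\begin{proof}
Take $w\in\cW$ and a learner with regret less than $\eps$. Restricting the learner to
payoff vectors in $U$ gives a plan for $b=w$ with cost less than $\eps$. The cost is
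continuous, so we may assume that $w$ and the plan are rational. Let every player run
the learner of Lemma~\ref{lem:plan}, with batches of one round. In round $t$ their
choices form a profile $s^t$, and player $i$ is then given $u_i(s^t)$. Each of the
$T$ rounds takes polynomial time, and every player has regret at most $\eps$.
\end{proof}

\paragraph{The lower bound.}
A \emph{memoryless adversary} consists of a finite set $\Omega$ of \emph{roles} and
an arbitrary function
\[
A:(\Delta_m)^\Omega\to U^\Omega.
\]
It sees one strategy $x(\omega)$ for each role, and returns one payoff vector
$A(x)(\omega)$ for each role. We say that it \emph{forces regret $R$} if, for all
$x^1,\dots,x^T\in(\Delta_m)^\Omega$ and all $w\in\cW$, there are $\omega\in\Omega$
and $\phi\in\Phi$ with
\begin{equation}\label{eq:force}
\sum_{t=1}^T w_t\,g_\phi\bigl(x^t(\omega),A(x^t)(\omega)\bigr)\ge R.
\end{equation}
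We first show that a graphical game can simulate any memoryless adversary, however
discontinuous it is. We then construct one that forces regret arbitrarily close to
$\theta$.

\begin{lemma}\label{lem:transfer}
Suppose that a memoryless adversary with role set $\Omega$ forces regret $R$, and let
$\beta\in(0,1)$ be a constant with $\beta<R$. Then it is \ppad-hard to find a
$T$-sparse $(R-\beta)$-equilibrium. This holds even when all payoff vectors lie in
$U$ and the in-degree is at most $(mT|\Omega|/\beta)^{O(1)}$.
\end{lemma}
\begin{proof}
Given a \pc\ instance, apply Lemma~\ref{lem:round} with $D=m|\Omega|$,
$q=\lceil8m/\beta\rceil$ and $\eta=1/(2T)$. We view $(\Delta_m)^\Omega$ as a subset
of $[0,1]^D$. For each grid point $y\in\{0,\frac1q,\dots,1\}^D$, fix a point
$x_y\in(\Delta_m)^\Omega$ that is closest to $y$ in the $\ell_\infty$ norm. The values
$A(x_y)$ form a table of constant size. Let
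$Q=\lceil2\gamma^{-2}\ln(16LD/\beta)\rceil$.

The game has a player $(j,\omega,\ell)$ for every block $j\in J$, role
$\omega\in\Omega$, and index $\ell\in[Q]$. Her payoff vector at an action profile is
defined as follows.
\begin{itemize}
\item Replace her own action by action $1$. For each block $j'$, role $\omega'$ and
action $a$, let $\widehat X_{j'}(\omega')(a)$ be the fraction of the $Q$ players
$(j',\omega',\cdot)$ who play $a$.
\item Compute $y=\rho_j(\widehat X)$. Her payoff vector is $A(x_y)(\omega)\in U$.
\end{itemize}
Her in-neighbours are the other players in the blocks that $\rho_j$ reads. The
in-degree is at most $L|\Omega|Q$, which is within the stated bound. In particular,
the game can be written down in polynomial time.

Let $s^1,\dots,s^T$ and $w$ be a $T$-sparse $(R-\beta)$-equilibrium. Define
\[
X^t_j(\omega)=\frac1Q\sum_{\ell=1}^Q s^t_{(j,\omega,\ell)}.
\]
We claim that more than $\eta|J|$ blocks are unstable at some $X^t$. By
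Lemma~\ref{lem:round} this yields a solution, and Theorem~\ref{thm:pcp} then
completes the proof.

Suppose that the claim fails. Since $T\eta<1$, some block $j$ is stable at all of
$X^1,\dots,X^T$. Put $y^t=\rho_j(X^t)$ and $x^t=x_{y^t}$. The point $X^t_j$ lies in
$(\Delta_m)^\Omega$ and is within $1/q$ of $y^t$, so $x^t$ is also within $1/q$ of
$y^t$. Hence, for every role $\omega$,
\begin{equation}\label{eq:strat}
\|x^t(\omega)-X^t_j(\omega)\|_1\le2m/q\le\beta/4.
\end{equation}

Fix a player $(j,\omega,\ell)$, and draw the actions from $s^t$. Replacing her action
changes each frequency by at most $1/Q\le\gamma/2$. By Hoeffding's
inequality~\cite{Hoe63}, the vector $\widehat X$ is within $\gamma$ of $X^t$ on all
coordinates read by $\rho_j$, except with probability at most
$2LD\exp(-Q\gamma^2/2)\le\beta/8$. When it is, stability gives
$\rho_j(\widehat X)=y^t$. Therefore
\begin{equation}\label{eq:pay}
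\|u_{(j,\omega,\ell)}(s^t)-A(x^t)(\omega)\|_\infty\le\beta/8.
\end{equation}

Now take $\omega$ and $\phi$ as in \eqref{eq:force}. Using \eqref{eq:lip} with
\eqref{eq:pay}, then linearity, and then \eqref{eq:lip} with \eqref{eq:strat}, we get
\begin{align*}
\frac1Q\sum_{\ell=1}^Q\sum_{t=1}^T w_t\,
g_\phi\bigl(s^t_{(j,\omega,\ell)},u_{(j,\omega,\ell)}(s^t)\bigr)
&\ge\sum_{t=1}^T w_t\,g_\phi\bigl(X^t_j(\omega),A(x^t)(\omega)\bigr)-\frac\beta4\\
&\ge R-\frac\beta2.
\end{align*}
So one of these $Q$ players gains more than $R-\beta$ from $\phi$, which is a
contradiction.
\end{proof}

\paragraph{Colours.}
Our adversary cannot see the order of the rounds, so it creates an order with the
following digraph. Such digraphs exist by~\cite{AHLNVW15}. We give a direct
construction, in the style of bounded time-stamps~\cite{IL93}.

\begin{lemma}\label{lem:colours}
For all $K,T\ge1$ there is a finite digraph, whose vertices we call \emph{colours},
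such that:
\begin{enumerate}
\item for every set of at most $K$ colours, some colour has an arc to each of them;
\item there is no directed cycle of length at most $T$, and in particular no loop.
\end{enumerate}
\end{lemma}
\begin{proof}
A colour $c$ is a chain $c[0]\subseteq\dots\subseteq c[T-1]$ of non-empty subsets of
$[(K+1)^T]$ with $|c[i]|\le(K+1)^i$. There is an arc $c\to c'$ when
\[
c[0]\cap c'[T-1]=\emptyset
\qquad\text{and}\qquad
c'[i]\subseteq c[i+1]\ \text{ for } 0\le i\le T-2.
\]
Let $\Lambda$ be a set of at most $K$ colours. Since $K(K+1)^{T-1}<(K+1)^T$, some
element $a$ lies outside $c'[T-1]$ for all $c'\in\Lambda$. Put $c[0]=\{a\}$ and
$c[i+1]=\{a\}\cup\bigcup_{c'\in\Lambda}c'[i]$. These sets form a chain, and
$|c[i+1]|\le1+K(K+1)^i\le(K+1)^{i+1}$. So $c$ is a colour, and it has an arc to each
member of $\Lambda$.

If $c_1\to\dots\to c_\ell$ is a walk with $1\le\ell\le T$, then
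$c_\ell[0]\subseteq c_1[\ell-1]\subseteq c_1[T-1]$. Hence there is no arc
$c_\ell\to c_1$.
\end{proof}

\paragraph{The adversary.}
A role will specify a payoff vector for every colour, and the adversary will answer
with a single colour. Strategies can be well informed about only a few colours. The
adversary picks a colour that has an arc to all of those.

\begin{lemma}\label{lem:adversary}
For every $\beta>0$, some memoryless adversary forces regret $\theta-\beta$.
\end{lemma}
\begin{proof}
Let $\tau=\beta/(m\,2^T|U|^T)$ and $K=\lceil T/\tau^2\rceil$. Let $C$ be the set of
colours from Lemma~\ref{lem:colours}, and let $\Omega=U^C$, with the uniform
distribution.

We use the Efron--Stein decomposition~\cite[Section~8.3]{OD14}. Every
$x:\Omega\to\Delta_m$ can be written as $x=\sum_{I\subseteq C}x_I$. The functions
$x_I:\Omega\to\R^m$ are pairwise orthogonal, $x_I$ depends only on $\omega_I$, and
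$\E[x\mid\omega_S]=\sum_{I\subseteq S}x_I$ for every $S\subseteq C$.

Call $I$ \emph{heavy} if $|I|\le T$ and $\E\|x_I\|_2^2\ge\tau^2$. Let $\Lambda(x)$ be
the union of the heavy sets. As $\sum_I\E\|x_I\|_2^2=\E\|x\|_2^2\le1$, we have
$|\Lambda(x)|\le K$. Choose a colour $\chi(x)$ with an arc to every colour in
$\Lambda(x)$, and define
\[
A(x)(\omega)=\omega_{\chi(x)}.
\]

We first check that $x$ carries little information about colours outside
$\Lambda(x)$. Let $|S|\le T$, and let $I\subseteq S$ with $I\not\subseteq\Lambda(x)$.
Then $I$ is not heavy. Each value of $\omega_I$ has probability at least $|U|^{-T}$,
so $\|x_I(\omega)\|_1\le m\tau|U|^T$ for every $\omega$. There are at most $2^T$ such
sets $I$. Thus, at every $\omega$,
\begin{equation}\label{eq:forget}
\bigl\|\E[x\mid\omega_S]-\E[x\mid\omega_{S\cap\Lambda(x)}]\bigr\|_1\le\beta.
\end{equation}

Now fix $x^1,\dots,x^T$ and $w\in\cW$, and let $S=\{\chi(x^t):t\in[T]\}$. This set has
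at most $T$ colours, so it induces an acyclic digraph. List it as $c_1,\dots,c_r$ so
that every arc inside $S$ goes from a later colour to an earlier one. Let batch $B_i$
consist of the rounds $t$ with $\chi(x^t)=c_i$, and let $b_i=\sum_{t\in B_i}w_t$. For
$t\in B_i$, the colour $c_i$ has an arc to each colour in $\Lambda(x^t)$, and so
\[
S\cap\Lambda(x^t)\subseteq\{c_1,\dots,c_{i-1}\}.
\]
Write $\alpha_i=\omega_{c_i}$. For $t\in B_i$, the strategy
$\bar x^t=\E[x^t\mid\omega_{S\cap\Lambda(x^t)}]$ is therefore a function of
$\alpha_1,\dots,\alpha_{i-1}$ alone. We obtain a plan for $b$ by setting
$p_i=b_i^{-1}\sum_{t\in B_i}w_t\bar x^t$, with $p_i$ arbitrary if $b_i=0$.

Reorder the rounds so that the batches appear as $B_1,\dots,B_r$. The reordered weight
vector $w'$ lies in $\cW$. By Lemma~\ref{lem:plan}, the cost of our plan is at least
$V(w')\ge\theta$. So there are $\alpha\in U^r$ and $\phi\in\Phi$ with
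\[
\sum_{i=1}^r\sum_{t\in B_i}w_t\,g_\phi\bigl(\bar x^t(\alpha),\alpha_i\bigr)\ge\theta.
\]
Condition on the event that $\omega_{c_i}=\alpha_i$ for all $i$. On this event
$A(x^t)(\omega)=\alpha_i$ for all $t\in B_i$. By linearity, \eqref{eq:lip} and
\eqref{eq:forget}, the conditional expectation of
\[
\sum_{t=1}^T w_t\,g_\phi\bigl(x^t(\omega),A(x^t)(\omega)\bigr)
\]
is at least $\theta-\beta$. Hence some role $\omega$ attains at least this value.
\end{proof}

\paragraph{The hardness result.}
Let $0<\eps<\theta$, and put $\beta=(\theta-\eps)/2$. Note that $\beta<1$, because
$\theta\le1$. Lemma~\ref{lem:adversary} gives an adversary that forces regret
$\eps+\beta$. By Lemma~\ref{lem:transfer}, finding a $T$-sparse $\eps$-equilibrium is
then \ppad-hard. Together with Theorem~\ref{thm:upper}, this proves our main result.

\begin{theorem}\label{thm:main}
Fix $m$, $U$, $\Phi$, $T$ and a constant $\eps>0$. Consider the problem of finding a
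uniform $T$-sparse $\eps$-equilibrium of a $U$-game.
\begin{itemize}
\item If $\eps>\theta_T$, it can be solved in polynomial time.
\item If $\eps<\theta_T$, it is \ppad-complete, even when the in-degree is bounded by
a constant and all payoff vectors lie in $U$.
\end{itemize}
For equilibria with arbitrary weights, the same holds with $\theta_T^*$ in place of
$\theta_T$.
\end{theorem}

\section{Correlated and Coarse Correlated Equilibria}

In this section $U=\{0,1\}^m$. The upper bounds then apply to all graphical games with
$m$ actions, and the lower bounds hold for win-lose games. Each statement holds both
for uniform and for arbitrary weights.

\paragraph{Two actions.}
Let $m=2$, and let $\Phi$ consist of the constant maps. Suppose that the payoff vectors
are drawn independently and uniformly from $\{(1,0),(0,1)\}$. For every learner, the
best deviation then has expected gain $\frac12\E|\sum_tw_t\zeta_t|$, where the
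$\zeta_t$ are independent uniform signs. This is a convex and symmetric function of
$w$, so it is smallest at the uniform weights. For uniform weights, Cover~\cite{Cov65}
showed that this value is the minimax regret. Hence
\[
\theta_T^*=\theta_T=\frac1{2T}\,\E|\zeta_1+\dots+\zeta_T|
=2^{-T}\binom{T-1}{\lfloor(T-1)/2\rfloor}.
\]

\begin{corollary}
In two-action graphical games, a $T$-sparse $\eps$-CCE can be found in polynomial time
if $\eps>2^{-T}\binom{T-1}{\lfloor(T-1)/2\rfloor}$. The problem is \ppad-complete for
every positive constant $\eps$ below this value.
\end{corollary}

\paragraph{Correlated equilibria.}
Freedom in the weights has only a limited effect. For all $T$ and $N$,
\begin{equation}\label{eq:weights}
\theta_N\le\theta_T^*+2T/N.
\end{equation}
To see this, take a learner for $w\in\Delta_T$. Play its $t$th strategy for
$\lfloor w_tN\rfloor$ rounds, and then give it the average payoff vector of those
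rounds, or any vector of $U$ if there were none. Rounding the weights costs at most
$T/N$, and so do the leftover rounds.

Now let $\Phi$ contain all maps. The swap regret lower bounds of Dagan et
al.~\cite{DDFG24} and of Peng and Rubinstein~\cite{PR24b} give a constant $c_0>0$ with
the following property. For all small $\eps$, and for $m$ large enough in terms of
$\eps$, we have $\theta_N\ge2\eps$ at $N=\lfloor\exp(\eps^{-c_0})\rfloor$. By
\eqref{eq:weights}, $\theta_T\ge\theta_T^*>\eps$ whenever $T<\eps N/2$. Taking
$c=c_0/2$ gives the following.

\begin{corollary}
There is a constant $c>0$ such that, for every sufficiently small constant $\eps>0$,
there is a constant $m$ for which finding a $T$-sparse $\eps$-CE of an $m$-action
graphical game is \ppad-complete for every $T\le\exp(\eps^{-c})$.
\end{corollary}

\paragraph{Games of smaller degree.}
The adversary of Lemma~\ref{lem:adversary} has very many roles. For two actions,
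polynomially many roles suffice if we give up a constant factor.

\begin{theorem}\label{thm:degree}
For every constant $T\ge2$, finding a $T$-sparse $\frac1{4\sqrt T}$-CCE is
\ppad-complete in two-action graphical games of in-degree $T^{O(1)}$.
\end{theorem}
\begin{proof}
Let $\Omega$ be a uniform sample space of size $T^{O(1)}$ that carries $4$-wise
independent uniform signs $\zeta_1,\dots,\zeta_{200T}$~\cite{ABI86}. Given
$x\in(\Delta_2)^\Omega$, let $y(\omega)=x(\omega)(1)-x(\omega)(2)$. The signs are
orthonormal and $\E\,y^2\le1$. By Bessel's inequality, some index $c$ has
$|\E[y\zeta_c]|\le1/\sqrt{200T}$. Fix such a $c$, and let $A(x)(\omega)$ be $(1,0)$ if
$\zeta_c(\omega)=1$, and $(0,1)$ otherwise.

Consider $x^1,\dots,x^T$, with corresponding functions $y^t$ and indices $c_t$, and let
$w\in\Delta_T$. Put $Z=\sum_tw_t\zeta_{c_t}$. The best constant deviation for role
$\omega$ gains
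\[
\frac12\Bigl(|Z(\omega)|-\sum_tw_t\,y^t(\omega)\,\zeta_{c_t}(\omega)\Bigr).
\]
Since $Z$ is a convex combination of at most $T$ distinct signs, $\E Z^2\ge1/T$. By
$4$-wise independence, $\E Z^4\le3(\E Z^2)^2$. H\"older's inequality then gives
$\E|Z|\ge(\E Z^2)^{3/2}/(\E Z^4)^{1/2}\ge1/\sqrt{3T}$. So the average gain over the
roles is at least
\[
\frac12\Bigl(\frac1{\sqrt{3T}}-\frac1{\sqrt{200T}}\Bigr)\ge\frac{0.253}{\sqrt T}.
\]
Now apply Lemma~\ref{lem:transfer} with $R=0.253/\sqrt T$ and $\beta=0.003/\sqrt T$.
\end{proof}

Consequently, unless \ppad\ has polynomial-time algorithms, any bound on total regret
that an efficient algorithm guarantees for all horizons, in all graphical games of
in-degree $d$, must be at least $d^{\Omega(1)}$. This holds even for centralized
algorithms that know the game.

\section{Conclusions}

For graphical games and any constant sparsity, the best approximation achievable in
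polynomial time is the one that the players obtain by treating each other as
adversaries. Knowing the game and coordinating the players do not improve the
worst-case guarantee. Our methods leave the following questions open.
\begin{itemize}
\item How does the threshold depend on the in-degree? Theorem~\ref{thm:main} is exact
only when the degree may be a large constant, and Theorem~\ref{thm:degree} does not
determine the right exponent.
\item What are the thresholds in polymatrix games, or with a fixed number of players?
Our simulation measures mixed strategies precisely and reacts to them non-linearly, so
it does not apply there. In particular, it does not decide whether three-player games
admit efficiently computable $\eps$-CCE whose sparsity depends only on
$\eps$~\cite{CDFGP26}.
\item Is Theorem~\ref{thm:pcp} needed? The one-round result of~\cite{DFHM23} does not
use it. We use it to find a block that is stable in all $T$ rounds at once.
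\end{itemize}

\end{document}
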